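\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\curve}{\mathcal{C}}
\newcommand{\Tau}{\widehat{\mathcal{T}}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Bor}{\mathfrak{B}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Borel Summation on Spectral Curves\\ and Hirota Equations beyond All Orders}
\author{Claude}
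\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Borot and Eynard studied a formal series in $1/N$, built from the topological recursion and the theta function of a spectral curve, and checked Hirota equations for it to the first two orders. Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin proved these equations to all orders, as identities between formal series. We prove that they hold at finite $N$. For every regular spectral curve, of any genus and any degree, the series is Borel summable in all directions outside a set of Hausdorff dimension zero, and the sums satisfy Hirota equations exactly. The Borel transform extends to the plane cut along a locally finite family of half-lines, directed by periods of the curve. The same follows for the free energy, the correlators and the wave function of the topological recursion. For the curves $y^2=P(x)$, the Tau function and the free energy are summable in every direction without saddle connection.

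\medskip\noindent
\emph{Key words:} topological recursion; Tau function; Hirota equations; Borel summation; spectral networks

\noindent\emph{2020 Mathematics Subject Classification:} 14H70; 34M60; 40G10
\end{abstract}

\section{Introduction}

Asymptotic solutions of integrable systems usually come as divergent series. An identity between such series ignores exponentially small terms, and does not by itself produce a function. Borel summation repairs both defects, provided one can continue the Borel transform to infinity and bound it there.

\subsection{Goal and motivations}

Our goal is to turn the formal Tau function of a spectral curve into a function of $N$ which satisfies Hirota equations exactly.

This Tau function was introduced in \cite{Ey,EM}. It is a series in $1/N$ whose coefficients combine the invariants of the topological recursion \cite{EO} with derivatives of a theta function. Borot and Eynard \cite{BE} conjectured that it satisfies Hirota equations, and proved it up to $o(1/N)$. The conjecture was proved to all orders in \cite{ABDKS1}, and again in \cite{ABDKS2}, for a larger class of initial data than ours. The associated differential systems were constructed in \cite{EGMO}. All these results concern formal series.

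Much less is known on the analytic side. For general regular curves, the factorial bounds of \cite{BEG} show that the Borel transforms converge near the origin. Summability has been established for particular curves of genus $0$, such as those of hypergeometric type \cite{IK} and those attached to the zero-parameter solutions of the Painlev\'e equations \cite{ALM}. For the elliptic curve of Painlev\'e I, it is still a working assumption \cite{Iw,IM,IT}. The broader expected picture is discussed in \cite{KS,IM}.

We prove summability for every regular spectral curve, in all directions outside a set of Hausdorff dimension zero (Theorem~\ref{main}). Regularity is the hypothesis under which the series is defined in \cite{BE}, and we add no other. The genus and the degree are arbitrary, the plane curve may be singular, and the poles may be of any type. The Borel sums satisfy Hirota equations for all $N$ in a half-plane. As a consequence, the free energy $\sum_g N^{2-2g}F_g$ is Borel summable as well (Corollary~\ref{cor:TR}).

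The difficulty in degree $\geq3$ is that Stokes lines cross and create new Stokes lines \cite{BNR}. The resulting spectral network \cite{GMN} may have infinitely many lines; see \cite{Ku} for its generic existence. We show that the weighted number of lines grows at most exponentially with their action, and that this suffices to solve a Riemann--Hilbert problem on the network, uniformly for $N$ in sectors of opening arbitrarily close to $\pi$.

Several ideas are borrowed. The gluing of theta functions with Airy functions comes from the steepest descent method \cite{DKMVZ}, which we use in a $\bar\partial$ form as in \cite{MM}. That determinantal correlators satisfy loop equations was observed in \cite{BerE}. Hao and Neitzke \cite{HN} proposed to represent Tau functions by Fredholm determinants on spectral networks. The description of a scattering diagram by a smooth solution of the Maurer--Cartan equation is due to Fukaya \cite{Fu} and to Chan, Leung and Ma \cite{CLM}.

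\subsection{Outline of the article}

Section~\ref{sec:geo} introduces the periods which govern the Borel plane. Section~\ref{sec:tau} recalls the Tau function and states the main theorem. In Section~\ref{sec:rec} we express all our series through a single formal matrix $R(x)$. We build the Stokes network in Section~\ref{sec:net}, and use it to resum $R$ in Section~\ref{sec:res}. The main theorem is deduced in Section~\ref{sec:hir}, and its consequences in Section~\ref{sec:cons}. A geometric lemma is proved in Appendix~\ref{app}.

\section{Geometry of the spectral curve}\label{sec:geo}

\subsection{Notations}

A spectral curve $\mathcal S=(\curve,X,Y)$ consists of a compact connected Riemann surface of genus $\mathfrak g$, with a symplectic basis of cycles $(\mathcal A,\mathcal B)$, and two meromorphic functions. We set $\omega=Y\dd X$ and $d=\deg X$. We write $\dd\mathbf u$ for the vector of normalized holomorphic forms, $\tau$ for the period matrix, $E$ for the prime form and $B$ for the Bergman kernel.

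We assume throughout that $\mathcal S$ is \emph{regular}: the zeroes $a\in\mathcal R$ of $\dd X$ are simple, and $Y$ is holomorphic there with $\dd Y(a)\neq0$. The values $X(a)$ are the branchpoints. If $\omega$ is holomorphic at $p$, we denote by $\Phi_p$ its local primitive vanishing at $p$. Near $a\in\mathcal R$ we have the involution $z\mapsto\bar z$ preserving $X$, and the odd local coordinate $\zeta$ defined by
\[
\Phi_a(z)-\Phi_a(\bar z)=\tfrac43\zeta^3 .
\]

Let $\widetilde\curve$ be the normalization of $\{(z,z'):X(z)=X(z')\}$, with the $1$-form $\lambda=\omega(z)-\omega(z')$. A component on which $\lambda\equiv0$, such as the diagonal, is called \emph{null}.

We fix finitely many distinct \emph{marked points} on $\curve$, away from $\mathcal R$ and from the poles of $X$ and $Y$. Let $Z\subset\mathbb P^1$ be the finite set consisting of $\infty$, the branchpoints, and the images of the poles of $Y$, of the isolated zeroes of $\lambda$, and of the marked points. We put $U=\mathbb P^1\setminus Z$, denote by $\varrho(x)$ the spherical distance from $x$ to $Z$, and fix small disjoint closed discs $D_x$ centered at the points $x\in Z$.

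\subsection{Paths and geodesics}

Let $\PP$ be the set of paths $\gamma$ in $X^{-1}(U)$ going from a point $z'$ to a point $z$ with $X(z)=X(z')$, taken up to homology with fixed endpoints. It is a covering space of $U$, and it maps to $\widetilde\curve$. The product $\gamma'\gamma''$ is defined when $\gamma'$ starts where $\gamma''$ ends. The \emph{action} and the \emph{mass}
\[
\phi(\gamma)=\int_\gamma\omega,\qquad m(\gamma)=\Re\phi(\gamma)
\]
are additive, and $\dd\phi=\lambda$. A \emph{geodesic of direction $t$} is a curve in $\PP$, above a non-null component, along which $\phi$ moves with velocity $e^{\ii t}$. Its length is measured by $|\lambda|$.

Choose closed real forms $\eta_k$ representing a basis of $H^1(X^{-1}(U),\mathbb R)$. We take them equal to constant multiples of $\dd\arg(X-x)$ near each point above $x\in Z$, and of $\dd\arg X$ if $x=\infty$. The \emph{height} $\|\gamma\|=\sum_k|\int_\gamma\eta_k|$ is subadditive. The number of points of height $\leq T$ in a fiber of $\PP\to U$ is bounded by a fixed polynomial in $T$.

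We call \emph{unit arc} the projection to $U$ of a geodesic of length $\leq1$.

\begin{lemma}\label{lem:tame}
There is a constant $C$, independent of the directions, with the following properties. Two unit arcs have at most $C$ transversal crossings. A unit arc has Euclidean length at most $Cr$ inside any disc of radius $r$. The height varies by at most $C$ along a geodesic of length $\leq1$.
\end{lemma}

\begin{proof}
Cover the non-null components by finitely many charts in which either $\lambda=\dd(v^k)$, or $1/\lambda$ is a holomorphic vector field. In the first case, short geodesics form a semialgebraic family. In the second, they depend analytically on the initial point, the direction and the time. Composing a fixed number of short steps, we see that the graph of the geodesic flow for times $\leq1$ is a relatively compact subanalytic set.

In a relatively compact subanalytic family, the number of connected components of the fibers is bounded (Gabrielov's theorem, see \cite{BM}). This bounds the number of transversal crossings of a unit arc with another one, with a line, or with a circle. Crofton's formula then bounds the length in a disc and the spherical length. Counting crossings with the lines through a point bounds the total variation of the argument about this point. Hence the integrals of the $\eta_k$ are bounded.
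\end{proof}

\subsection{Periods and admissible directions}

Let $p\in\widetilde\curve$ be a point above $x\in Z$ at which $\lambda$ has no pole. If the endpoints $(z,z')$ of $\gamma$ lie in the disc around $p$ which covers $D_x$, we say that
\begin{equation}\label{period}
c=\phi(\gamma)+\int_{(z,z')}^{p}\lambda
\end{equation}
is a \emph{period} of height at most $\|\gamma\|$. Periods are thus integrals of $\omega$ along closed cycles, or between two points of a fiber above $Z$. Moving $(z,z')$ to a base point of the disc does not change $c$, and changes the height by a bounded amount. So there are polynomially many periods of height at most $T$.

\begin{definition}
Let $\Lambda$ be the set of periods $c\neq0$ of height at most $C_*|c|$, where $C_*=C_*(\mathcal S,Z)$ is the constant fixed in Appendix~\ref{app}. A direction $\theta$ is \emph{admissible} if there exists $K$ such that
\begin{equation}\label{dio}
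\dist(re^{\ii\theta},\Lambda)\geq e^{-K(1+r)}\qquad\text{for all } r\geq0 .
\end{equation}
\end{definition}

The set $\Lambda$ has polynomially many points in the disc of radius $T$. If $\theta$ is not admissible, then either $\theta=\arg c$ for some $c\in\Lambda$, or $|\theta-\arg c|\leq e^{-|c|}$ for infinitely many $c\in\Lambda$. Since $\sum_{c\in\Lambda}e^{-\delta|c|}<\infty$ for every $\delta>0$, \emph{the non-admissible directions form a set of Hausdorff dimension zero}.

\section{The Tau function and its Borel sum}\label{sec:tau}

\subsection{Tau function, spinor kernel and correlators}

Let $\omega_n^{(g)}$ be the forms of the topological recursion \cite{EO}, with $\omega_1^{(0)}=\omega$, $\omega_2^{(0)}=B$ and recursion kernel\footnote{The kernel is printed with the opposite sign in \cite{BE}, which multiplies the stable forms with $n\geq1$ by $(-1)^n$. Our sign is the one for which the loop equations hold with $\omega_1^{(0)}=\omega$.} $\frac12\int_{\bar z}^zB(z_0,\cdot)/(\omega(z)-\omega(\bar z))$. For $2g-2+n>0$ they are symmetric, have poles only at $\mathcal R$, and have no residues and no $\mathcal A$-periods. In this range they satisfy
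\begin{equation}\label{dilaton}
\sum_{a\in\mathcal R}\Res_{z\to a}\Phi_a(z)\,\omega^{(g)}_{n+1}(z,\cdot)=(2-2g-n)\,\omega_n^{(g)},
\end{equation}
which for $n=0$ is the definition of $F_g=\omega_0^{(g)}$.

For $\xi=(\xi',\xi'')\in\mathbb C^{2\mathfrak g}$ and a $1$-chain $\Sigma$ with complex coefficients, we define
\begin{equation}\label{deftau}
\Tau(\Sigma)=\sum_{q\in\mathbb Z^{\mathfrak g}+\xi'}e^{\ii\pi q\cdot\tau q+2\ii\pi q\cdot(\xi''+\int_\Sigma\dd\mathbf u)}
\exp\Bigg(\sum_{2g-2+n>0}\frac{N^{2-2g-n}}{n!}\int_{(\Sigma+q\cdot\mathcal B)^n}\omega_n^{(g)}\Bigg).
\end{equation}
This is a power series in $1/N$ whose coefficients are entire in $\xi$. We write $\Tau=\Tau(0)$, and $\Theta(\xi)$ for its leading coefficient. The Tau function with characteristics $[\mu,\nu]$ of \cite{BE} is
\begin{equation}\label{dict}
e^{N^2F_0+F_1-2\ii\pi\xi'\cdot\nu}\,\Tau,\qquad
\xi'=\mu-\frac N{2\ii\pi}\oint_{\mathcal A}\omega,\qquad \xi''=\nu+\frac N{2\ii\pi}\oint_{\mathcal B}\omega .
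\end{equation}
As in \cite{BE}, the phases $\xi$ are held fixed when expanding in $1/N$.

We write $\Tau_{12}$ when $\Sigma$ is a path from $z_2$ to $z_1$ in a fundamental domain, and $\Tau_{1234}$ when a path from $z_4$ to $z_3$ is added. We set $E_{ij}=E(z_i,z_j)$. When $\Theta(\xi)\neq0$, the spinor kernel and the correlators are defined by
\begin{gather*}
\psi(z_1,z_2)=e^{N\int_{z_2}^{z_1}\omega}\,\hat\psi(z_1,z_2),\qquad \hat\psi(z_1,z_2)=\frac{\Tau_{12}}{E_{12}\Tau},\\
\ln\frac{\Tau(s\Sigma)}{\Tau}=\sum_{n\geq1}\frac{s^n}{n!}\int_{\Sigma^n}\big(W_n-\delta_{n,1}N\omega-\delta_{n,2}B\big).
\end{gather*}
The disconnected correlators are denoted by $\overline W_n$. Adding $s\mathcal A_j$ to $\Sigma$ amounts to shifting $\xi''_j$ by $s$, so
\begin{equation}\label{Aper}
\oint_{\mathcal A_j}W_{n+1}(\cdot,I)=\partial_{\xi''_j}W_n(I),\qquad I=(z_1,\dots,z_n),\quad n\geq1 .
\end{equation}
The loop equations state that, for generic $I$ and $n\geq 0$, the two functions
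\begin{equation}\label{loop}
\frac{\overline W_{n+1}(z,I)+\overline W_{n+1}(\bar z,I)}{\dd X(z)},\qquad \frac{\overline W_{n+2}(z,\bar z,I)}{\dd X(z)^2}
\end{equation}
are holomorphic at $z=a\in\mathcal R$. They hold for each term of the sum over $q$, by the loop equations of the topological recursion, and therefore for the sum \cite{BE,ABDKS1}. Equivalently, the two numerators in \eqref{loop} may be replaced by their connected versions
\[
W_{n+1}(z,I)+W_{n+1}(\bar z,I),\qquad W_{n+2}(z,\bar z,I)+\sum_{I_1\sqcup I_2=I}W_{1+|I_1|}(z,I_1)W_{1+|I_2|}(\bar z,I_2).
\]

\subsection{Borel summation}

The Borel transform of a Laurent series $f=\sum_k f_kN^{-k}$ is $\Bor f(s)=\sum_{k\geq1}f_ks^{k-1}/(k-1)!$.

\begin{definition}
The series $f$ is \emph{summable in the direction $\theta$} if, for some $C$, the series $\Bor f$ converges near $0$, extends holomorphically to
\[
\{|s|<1/C\}\cup\{|\arg s-\theta|<e^{-C(1+|s|)}\},
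\]
and is bounded there by $Ce^{C|s|}$. Its \emph{sum} is
\[
f^\theta(N)=\sum_{k\leq0}f_kN^{-k}+\int_0^{e^{\ii\theta}\infty}e^{-Ns}\,\Bor f(s)\,\dd s,\qquad \Re(Ne^{\ii\theta})>C .
\]
\end{definition}

The sum has $f$ as its asymptotic expansion. The above domain is star-shaped, so convolutions are computed on segments and the usual estimates apply. Summable series therefore form an algebra, and summation is a morphism. This algebra is stable under multiplication by $N$ (by Cauchy's estimate), under $\partial_N$, under integration of $O(N^{-2})$ series, and under substitution of $O(N^{-1})$ series into convergent power series. The same operations preserve the holomorphy of $\Bor f$ on any given star-shaped domain.

\begin{theorem}\label{main}
Let $\mathcal S$ be a regular spectral curve with marked points $z_i$. Let $f$ be one of the series $\Tau$, $\Tau_{12}$, $\Tau_{1234}$ for any $\xi$, or one of $\hat\psi(z_1,z_2)$, $W_n(z_1,\dots,z_n)$ for $\Theta(\xi)\neq0$.
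\begin{itemize}
\item[$(i)$] $\Bor f$ converges near $0$. It extends holomorphically to the complement of a locally finite union of half-lines, each contained in a ray $\mathbb R_{>0}\,c$ with $c\in\Lambda$.
\item[$(ii)$] $f$ is summable in every admissible direction $\theta$, locally uniformly in $\xi$.
\item[$(iii)$] For admissible $\theta$ and all $N$ in a half-plane $\Re(Ne^{\ii\theta})>C$, the sums satisfy Hirota equation
\begin{equation}\label{hirota}
E_{13}E_{42}\,\Tau_{1234}^\theta\,\Tau^\theta=E_{14}E_{32}\,\Tau^\theta_{12}\,\Tau^\theta_{34}-E_{12}E_{34}\,\Tau^\theta_{14}\,\Tau^\theta_{32}.
\end{equation}
\end{itemize}
\end{theorem}

Equation \eqref{hirota} is the equation conjectured in \cite[Section~7]{BE}, with its exponential and prime form factors taken out. An integer shift of $\xi$ multiplies \eqref{deftau} by a constant, so the half-plane is uniform when $\Im\xi$ is bounded. One may then make the substitution \eqref{dict} in the sums. For instance, fixed $[\mu,\nu]$ and large real $N$ are allowed when $|\theta|<\pi/2$ and the $\mathcal A$- and $\mathcal B$-periods of $\omega$ are imaginary.

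\section{Reconstruction formula}\label{sec:rec}

Until the end of Section~\ref{sec:res}, we assume $\Theta(\xi)\neq0$.

\subsection{Gluing of Airy series}

The leading order $S$ of $\hat\psi$ is the Szeg\H{o} kernel. We divide spinors by $\sqrt{\dd X}$ whenever we put them in a matrix. The $d\times d$ matrix $G(x_1,x_2)=(x_1-x_2)[S(z_1,z_2)]_{X(z_i)=x_i}$ satisfies $G(x,x)=\mathbf 1$ and the duality equation $G(x_1,x_2)G(x_2,x_3)=G(x_1,x_3)$; see \cite{Ko} or \cite[Section~3.2]{BE}.

Fix $x_0\in U$ and set $\Psi_0(x)=G(x_0,x)$. We denote by $p(z)$ the columns of $\Psi_0$ and by $p^*(z)$ the rows of $\Psi_0^{-1}$. They have scalar monodromy on $X^{-1}(U)$, and grow at most like a power of $1/\varrho$.

Near $a\in\mathcal R$ we have $p(z)=\zeta^{-1/2}p_0(x)+\zeta^{1/2}p_1(x)$, with $p_0,p_1$ holomorphic. Let $M_a$ be the $2\times2$ matrix whose columns are $(\zeta^{-1/2},\zeta^{1/2})^t$, evaluated at $z$ and at $\bar z$. Near a branchpoint $b$,
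\[
\Psi_0=H_b\,\diag\big((M_a)_{X(a)=b},\mathbf 1\big)
\]
with $H_b$ holomorphic. Since $\det M_a$ is a nonzero constant, $\det\Psi_0$ is holomorphic at $b$. The same argument applies to the rows of $\Psi_0^{-1}$, so $H_b$ is invertible at $b$.

Define $A_0$ and $A_1$ by
\[
\mathrm{Ai}(v)=\frac{e^{-2w/3}}{2\sqrt\pi\,v^{1/4}}A_0(w),\qquad \mathrm{Ai}'(v)=-\frac{v^{1/4}e^{-2w/3}}{2\sqrt\pi}A_1(w),\qquad w=v^{3/2},
\]
and let $\hat A_j=1+O(1/w)$ be their asymptotic series. Let $\hat M_a$ be the matrix with columns
\begin{equation}\label{column}
\big(\zeta^{-1/2}\hat A_0(N\zeta^3),\ \zeta^{1/2}\hat A_1(N\zeta^3)\big)^t
\end{equation}
at $z$ and $\bar z$, and set $\Psi_a=\hat M_a\diag(e^{-N\Phi_a(z)},e^{-N\Phi_a(\bar z)})$. Up to a factor $e^{Nh(x)}$ with $h$ holomorphic, the columns of $\Psi_a$ are of the form $(N^{1/6}y,-N^{-1/6}y')^t$, where $y$ is a formal solution of the Airy equation evaluated at $N^{2/3}\zeta^2$. Hence
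\begin{equation}\label{airyhol}
(\partial_x\Psi_a)\Psi_a^{-1}\quad\text{and}\quad(\partial_N\Psi_a)\Psi_a^{-1}\quad\text{are holomorphic at } b .
\end{equation}

The series $\hat J_b=H_b\diag((\hat M_aM_a^{-1})_a,\mathbf 1)H_b^{-1}=\mathbf 1+O(1/N)$ has coefficients meromorphic at $b$. Matching polar parts order by order gives a unique series
\[
R(x)=\mathbf 1+\sum_{k\geq1}N^{-k}R^{(k)}(x)
\]
such that the $R^{(k)}$ are rational, vanish at $\infty$ and have poles only at the branchpoints, and such that $R_b=R\hat J_b^{-1}$ is holomorphic at each branchpoint $b$. For the other points $x\in Z$ we set $R_x=R$. We call \emph{jets of $R$} the Taylor coefficients of the entries of $R_x-\mathbf 1$ at the points $x\in Z$. The matrix $\hat\Psi=R\Psi_0$ satisfies
\begin{equation}\label{block}
\hat\Psi=R_bH_b\,\diag\big((\hat M_a)_{X(a)=b},\mathbf 1\big)\qquad\text{near } b .
\end{equation}

\subsection{Spinor kernel and correlators}

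Let $K(z_1,z_2)$ be a kernel equal to $\sqrt{\dd z_1\dd z_2}/(z_1-z_2)$ plus a holomorphic term near the diagonal, in a local coordinate. Let $W_1^K$ be the value of this term on the diagonal. For $n\geq2$, let $W_n^K=(-1)^{n-1}\sum_\sigma\prod_iK(z_i,z_{\sigma(i)})$, where $\sigma$ runs over the $n$-cycles. We shall use the exponential formula of the boson--fermion correspondence (see \cite[Section~2.1]{ABDKS2}): as formal series in $z_1-z_2$,
\begin{equation}\label{expo}
K(z_1,z_2)=\frac{\sqrt{\dd z_1\dd z_2}}{z_1-z_2}\exp\Bigg(\sum_{n\geq1}\frac1{n!}\int_{[z_2,z_1]^n}\Big(W_n^K-\delta_{n,2}\frac{\dd z\,\dd z'}{(z-z')^2}\Big)\Bigg).
\end{equation}
By their definition, $\psi$ and the $W_n$ are related by the same formula.

\begin{proposition}\label{prop:rec}
With $x_i=X(z_i)$, we have
\begin{equation}\label{rec}
\hat\psi(z_1,z_2)=\frac{p^*(z_1)R(x_1)^{-1}R(x_2)p(z_2)}{x_1-x_2}\sqrt{\dd x_1\dd x_2},
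\end{equation}
and $W_n=W_n^\psi$ for all $n\geq1$.
\end{proposition}

The second assertion is the theorem of \cite{ABDKS1}. Our argument recovers it along the way.

\begin{proof}
Let $\hat K$ be the right hand side of \eqref{rec}, and $K=e^{N\int_{z_2}^{z_1}\omega}\hat K$. At each order, $\hat K-S$ is a meromorphic spinor with the monodromy of $S$. Its poles lie at $z_i\in\mathcal R$. Indeed, it is regular on the other sheets above a branchpoint by \eqref{block}, and above $\infty$ because $R(\infty)=\mathbf 1$. The difference $\hat\psi-S$ has the same properties, as one sees by shifting $q$ in \eqref{deftau}.

\emph{The $W_n^K$ satisfy the loop equations.} Let $\mathbb K$ be the matrix of values of $K$ at the points $z,\bar z,z_1,\dots,z_n$, with $W_1^K$ on the diagonal. By \eqref{airyhol} and \eqref{block}, the matrix $\diag(\Psi_a,\mathbf 1)\,\mathbb K\,\diag(\Psi_a^{-1},\mathbf 1)$ is holomorphic at $X(z)=b$. So is, therefore, $\det(\mathbb K+s\diag(1,1,0,\dots,0))$. The coefficients of $s^1$ and $s^0$ are the two functions \eqref{loop}.

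\emph{The $W_n^K$ satisfy \eqref{Aper}.} Consider the $1$-form $\eta(z)=\hat K(z_1,z)\,\partial_{\xi_j''}\hat K(z,z_2)$. It has no residue at $a\in\mathcal R$, because $\hat M_a$ is independent of $\xi$ and cancels from $\eta(z)+\eta(\bar z)$. Its only other pole is $z_1$, with residue $-\partial_{\xi''_j}\hat K(z_1,z_2)$. Its only monodromy is along $\mathcal B_j$, where it gains $-2\ii\pi\hat K(z_1,z)\hat K(z,z_2)$. The residue theorem on the fundamental domain gives
\[
\partial_{\xi''_j}K(z_1,z_2)=-\oint_{z\in\mathcal A_j}K(z_1,z)K(z,z_2).
\]
Inserting this in the definition of $W_n^K$ yields \eqref{Aper}.

\emph{Comparison.} Suppose that $W_n^K-W_n=N^{-k}\Delta_n+O(N^{-k-1})$ for all $n$, with $k\geq0$. The connected loop equations, at orders $N^{-k}$ and $N^{1-k}$ respectively, show that
\[
\frac{\Delta_{n+1}(z,I)+\Delta_{n+1}(\bar z,I)}{\dd X(z)},\qquad\frac{Y(\bar z)\Delta_{n+1}(z,I)+Y(z)\Delta_{n+1}(\bar z,I)}{\dd X(z)}
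\]
are holomorphic at $a$. Since $Y(z)-Y(\bar z)$ and $\dd X$ have simple zeroes, $\Delta_{n+1}$ has no pole at $a$. So all the $\Delta_n$ are holomorphic.

Let $\Delta$ be the coefficient of $N^{-k}$ in $\hat K-\hat\psi$. It vanishes if $k=0$. If $k\geq1$, formula \eqref{expo} gives $\Delta=S\sum_n\frac1{n!}\int_{[z_2,z_1]^n}\Delta_n$. Hence all the Taylor coefficients of $\Delta$ along the diagonal are holomorphic at $a$. A homogeneous component of $\Delta$ at $(a,a)$ has the form $\zeta_2^eg(\zeta_1/\zeta_2)$, with $g$ a Laurent polynomial. We get $g^{(j)}(1)=0$ for $j>e$, so this component is a polynomial in $\zeta_1,\zeta_2$. Thus $\Delta$ is holomorphic at $(a,a)$, and neither $z_1=a$ nor $z_2=a$ is a polar divisor. The residue theorem applied to $S(z_1,z)\Delta(z,z_2)$ now gives $\Delta=0$.

In particular $\Delta_1=0$. By \eqref{Aper} and induction on $n$, each $\Delta_{n+1}$ is holomorphic with zero $\mathcal A$-periods, and so vanishes. We conclude by induction on $k$.
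\end{proof}

\subsection{Tau function}

\begin{proposition}\label{prop:tau}
Let $\mathsf X=\hat\Psi^{-1}\partial_x\hat\Psi$ and $\mathsf M=\hat\Psi^{-1}\partial_N\hat\Psi$. Then
\[
\partial_N\ln\Tau=\frac{|\mathcal R|}{24N}+\Res_{x\to\infty}\tr(\mathsf X\mathsf M)\,\dd x-N\sum_{p}\Res_{z\to p}\mathsf M_{zz}\,\omega(z),
\]
where $p$ runs over the points which are poles of $X$ or of $Y$.
\end{proposition}

\begin{proof}
Apply \eqref{dilaton} to each term of \eqref{deftau}. The two forms not covered by \eqref{dilaton} contribute $\Res_a\Phi_a\omega_3^{(0)}=0$ and $\Res_a\Phi_a\omega_1^{(1)}=-1/24$. This gives
\[
\partial_N\ln\Tau=\frac{|\mathcal R|}{24N}+\sum_a\Res_a\Phi_aW_1 .
\]
By Proposition~\ref{prop:rec}, $W_1=N\omega-\mathsf X_{zz}\dd X$. Near a branchpoint $b$, let $\Phi$ be the diagonal matrix with entries $\Phi_a$ on the ramified sheets and $0$ on the others. By \eqref{airyhol} and \eqref{block}, the function $\tr[(\mathsf X-N\partial_x\Phi)(\mathsf M-\Phi)]$ is holomorphic at $b$. Its residue vanishes, which reads
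\[
\sum_{X(a)=b}\Res_a\Phi_aW_1=-\Res_b\tr(\mathsf X\mathsf M)\,\dd x+N\sum_{X(a)=b}\Res_a\mathsf M_{zz}\,\omega .
\]
At each order, $\tr(\mathsf X\mathsf M)$ is rational, with poles only at the branchpoints and $\infty$. Likewise $\mathsf M_{zz}$ is meromorphic on $\curve$, with poles only at $\mathcal R$ and above $\infty$. We sum over $b$ and use the residue theorem.
\end{proof}

It thus remains to resum the jets of $R$.

\section{The Stokes network}\label{sec:net}

Our series depend only on $N\omega$, so we may rotate $\omega$ and assume $\theta=0$. In Sections~\ref{sec:net} and~\ref{sec:res} we fix a cutoff $L\geq L_0$, where $L_0\geq8$ depends only on $\mathcal S$ and $Z$. We assume that
\begin{equation}\label{hyp}
\text{the inequality \eqref{dio} holds for } 0\leq r\leq L+1 .
\end{equation}
Constants may depend on $\mathcal S$, $Z$, $\theta$ and $K$, on a compact subset of $\{\Theta\neq0\}$ containing $\xi$, and on the jet under study. \emph{They never depend on $L$.} We set $\varepsilon=e^{-C_0L}$, with $C_0$ a large constant.

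\subsection{Trees}

Near $a\in\mathcal R$, consider the counterclockwise half-turns from $\bar z$ to $z$. Their action is $\frac43\zeta^3$, so in each direction three geodesics issue from $a$. We call them \emph{primary}.

We use only directions $|t|\leq2\varepsilon$, and only points of mass $\leq L$. Let $\NN_1$ be the set of points on primary geodesics. For $n\geq2$, let $\NN_n$ be the set of products $\gamma'\gamma''$ with $\gamma'\in\NN_k$ and $\gamma''\in\NN_{n-k}$, together with the points of the geodesics starting from them. A point of $\NN_n$ is thus the root of a binary tree of geodesics with $n$ leaves.

A small constant $m_1>0$ is fixed in Appendix~\ref{app}. The points of $\NN_1$ of mass $<m_1$ are called \emph{short}. They lie above the discs $\frac12D_b$ of half radius around the branchpoints. All other points of the $\NN_n$ are called \emph{long}.

\begin{lemma}\label{lem:tree}
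If $C_0$ is large enough, every long point $\gamma\in\NN_n$ lies above a non-null component. Its mass $m$ and its projection $x$ satisfy
\[
m\geq m_1,\qquad n+\|\gamma\|\leq Cm,\qquad \varrho(x)\geq e^{-Cm}.
\]
\end{lemma}

The proof is given in Appendix~\ref{app}. The lemma implies that $\NN_n$ is empty for $n>CL$, that the long points form a relatively compact subset of $\PP$, and that all our geodesics can be continued up to mass $L$.

\subsection{A flat connection}

We thicken the geodesics, which removes all questions of transversality. We also keep their direction $t$ as a variable. We work with smooth forms on $\{m<L\}\times[-\varepsilon,\varepsilon]$, with the associative product
\[
(\alpha\wedge\alpha')(\gamma)=\sum_{\gamma'\gamma''=\gamma}\alpha(\gamma')\wedge\alpha'(\gamma''),
\]
where tangent spaces are identified by projection to $U$.

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-\frac12]$ and to $1$ on $[\frac12,\infty)$. The primary geodesics sweep $3|\mathcal R|$ wedges. Let $\alpha_1$ be the sum over these wedges of the closed forms
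\[
\dd\chi\big((\arg\phi-t)/\varepsilon\big),
\]
each extended by zero. Let $V$ be the vector field whose flow is $\varphi_s(\phi,t)=(\phi+se^{\ii t},t)$. For $n\geq2$, define
\begin{equation}\label{MC}
\beta_n=\sum_{k=1}^{n-1}\alpha_k\wedge\alpha_{n-k},\qquad \alpha_n=-\int_0^\infty(\varphi_s)_*\,\iota_V\beta_n\,\dd s .
\end{equation}
By induction, $\alpha_n$ and $\beta_n$ vanish at $(\gamma,t)$ unless
\[
\gamma\in\NN_n\qquad\text{and}\qquad\arg\phi(\gamma)\in I_t:=[t-\varepsilon/2,\,t+\varepsilon/2].
\]
By Lemma~\ref{lem:tree}, the sums are finite, and the flow stays in a compact set until it leaves $\{m<L\}$. So \eqref{MC} defines smooth forms. We set $\alpha=\sum_n\alpha_n$.

\begin{lemma}\label{lem:flat}
We have $\dd\alpha+\alpha\wedge\alpha=0$. Above a region $\varrho\geq e^{-CL}$, the coefficients of $\alpha$ in the coordinates $(x,t)$ are bounded by $e^{C'L^2}$.
\end{lemma}

\begin{proof}
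Suppose $\dd\alpha_k=-\beta_k$ for $k<n$, with $\beta_1=0$. Then $\dd\beta_n=0$ by associativity, and Cartan's formula gives $\dd\alpha_n=\int_0^\infty\partial_s(\varphi_s)_*\beta_n\,\dd s=-\beta_n$.

We may assume that the region contains the projections of all long points. Each of the following is bounded there by a factor $e^{CL}$: the form $\alpha_1$, the derivatives of the change of coordinates $x\leftrightarrow\phi$, the number of terms in a product, the time of integration, and the differential of $\varphi_s$. The suprema $a_n$ of the $|\alpha_n|$ thus obey $a_n\leq e^{CL}\sum_ka_ka_{n-k}$. Hence $a_n\leq e^{C'Ln}$, and we recall that $n\leq CL$.
\end{proof}

\subsection{Exponential bound}

The next lemma gives a much better bound on average. Let $\alpha^t$ be the restriction of $\alpha$ to a fixed $t$. Let $\dd A$ be the area in the $x$-plane, and $\mathcal H_\Gamma$ the arclength measure of an arc $\Gamma$.

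\begin{lemma}\label{lem:count}
For every $\delta>0$ there exists $\kappa$, independent of $L$ and $t$, such that
\[
\sum_{\text{\rm long }\gamma\text{ \rm above }x}e^{-\kappa m(\gamma)}|\alpha^t(\gamma)|\,\dd A(x)\ \leq\ \int\mathcal H_\Gamma\,\dd\nu(\Gamma)
\]
for a measure $\nu$ of total weight at most $\delta$ on the set of unit arcs.
\end{lemma}

\begin{proof}
Write $e^{-\ii t}\phi=v_1+\ii v_2$ and $\beta_n^t=b_n\,\dd v_1\wedge\dd v_2$. Then
\[
\alpha_n^t=-\Big(\int_0^\infty b_n(v_1-s,v_2)\,\dd s\Big)\dd v_2 .
\]
So $|\alpha_n^t|$ is at most the transverse density of the family of geodesics of direction $t$ whose starting points are distributed according to $\nu_n=|\beta_n^t|$. Similarly, $|\alpha_1^t|$ is the transverse density of a family of primary geodesics, of total weight $M_1=3|\mathcal R|$, which start with mass $0$. For $n\geq2$ put $M_n=\int e^{-m}\dd\nu_n$.

Take the transverse coordinates of two such families as integration variables. We find that the integral of $e^{-m}$ against $|\alpha^t_k\wedge\alpha^t_{n-k}|$ is at most the integral, over pairs of geodesics, of the sum of $e^{-m}$ over their transversal crossings. Cut two geodesics with initial masses $m'$ and $m''$ into pieces of length $1$. By Lemma~\ref{lem:tame}, this sum is at most $C\sum_{j,j'\geq0}e^{-m'-m''-(j+j')/2}$. Therefore
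\[
M_n\leq C\sum_{k=1}^{n-1}M_kM_{n-k},
\]
and comparison with the Catalan numbers gives $M_n\leq C^n$, with a new constant.

For $n\geq2$, Lemma~\ref{lem:tree} gives $m\geq n/C$ on $\NN_n$. Hence $\int e^{-\kappa m}\dd\nu_n\leq C^ne^{-(\kappa-1)n/C}$. The sum of these quantities tends to $0$ as $\kappa\to\infty$, and so does the weight $M_1e^{-\kappa m_1}$ of the long parts of the primary geodesics. By the coarea formula, $|\alpha_n^t|\dd A$ is at most the average of arclength over the corresponding family. Cutting each geodesic into unit pieces, and summing a geometric series, we obtain $\nu$.
\end{proof}

\section{Resummation}\label{sec:res}

We take $N$ in the sector
\[
S_t=\{N:\ \Re((N-N_0)e^{\ii t'})\geq0\ \text{ for all } t'\in I_t\},
\]
where $N_0$ is a large constant. This sector has opening $\pi-\varepsilon$ and contains $[N_0,\infty)$. For $N\in S_t$ and $\arg\phi\in I_t$, we have $|e^{-N\phi}|\leq e^{-N_0m}$.

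\subsection{A \texorpdfstring{$\bar\partial$}{dbar} problem}

For a path $\gamma$ from $z'$ to $z$, let $\Pi(\gamma)=p(z)p^*(z')$, where $p(z)$ is the continuation of $p(z')$ along $\gamma$. This is a holomorphic matrix function on $\PP$, with $|\Pi|\leq Ce^{C\|\gamma\|}\varrho^{-C}$. For two paths above the same point, $\Pi(\gamma')\Pi(\gamma'')$ equals $\Pi(\gamma'\gamma'')$ if the product is defined, and vanishes otherwise. Define a matrix $1$-form on $U\times[-\varepsilon,\varepsilon]$ by
\[
\mathsf a=\sum_{\gamma\text{ above }x}\chi_L(m(\gamma))\,e^{-N\phi(\gamma)}\,\Pi(\gamma)\,\alpha(\gamma),\qquad \chi_L(m)=\chi\big(2(L-m)-\tfrac32\big).
\]
The cutoff equals $1$ for $m\leq L-1$ and $0$ for $m\geq L-\frac12$. From now on, forms are taken modulo $\dd x$, so that the holomorphic factor $e^{-N\phi}\Pi$ commutes with $\dd$. By Lemma~\ref{lem:flat}, only terms of total mass $\geq L-1$ survive in $\dd\mathsf a+\mathsf a\wedge\mathsf a$.

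Near a branchpoint $b$, let $\mathsf a_b$ be the contribution of the wedges issued above $b$, before they first leave $D_b$. We choose $L_0$ so that $\chi_L=1$ there. Define $J_b$ like $\hat J_b$, using in \eqref{column} the functions $A_j$ with the branch $|\arg\zeta^3-t|<\pi$. The connection formula of the Airy function reads
\begin{equation}\label{conn}
A_j(e^{\ii\pi}w)-A_j(e^{-\ii\pi}w)=(-1)^j\,\ii\,e^{-4w/3}A_j(w).
\end{equation}
It shows that $J_b$ is multiplied on the right by $\mathbf 1+e^{-N\phi}\Pi$ when $x$ crosses a primary geodesic of direction $t$ counterclockwise. We spread this jump over the wedge, using the factor $\mathbf 1+\chi((\arg\phi-t)/\varepsilon)\,e^{-N\phi}\Pi$, and keep the name $J_b$. Since $\Pi^2=0$ on the wedge, we get
\[
\dd J_b=J_b\,\mathsf a_b .
\]

For $|\arg w|\leq\pi$ we have $A_j(w)=1+O(|w|^{-1/6})$. For $N\in S_t$, the argument $w=N\zeta^3$ satisfies $|\arg w|<3\pi/2$. Moreover, $|\arg w|\geq\pi$ implies $\Re w\leq-N_0|\zeta|^3/2$, and then \eqref{conn} applies. The $2\times2$ blocks of $J_b$ have determinant $1$, by the Wronskian identity. Hence
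\begin{equation}\label{Jbound}
|J_b^{\pm1}-\mathbf 1|\leq CN_0^{-1/6}|x-b|^{-1}\qquad(N\in S_t).
\end{equation}

Let $\rho_b$ be a cutoff function supported in $D_b$ and equal to $1$ on $\frac12D_b$. The matrix $P=\mathbf 1+\sum_b\rho_b(J_b-\mathbf 1)$ is invertible on $U$ when $N_0$ is large. We define $\mathsf b$ and $\mathsf c$ by
\[
\mathsf b\,\dd\bar x+\mathsf c\,\dd t=(P\mathsf a-\dd P)P^{-1}.
\]
Outside the discs $D_b$ this form equals $\mathsf a$. Inside $D_b$,
\begin{equation}\label{bform}
P\mathsf a-\dd P=(1-\rho_b)\,\mathsf a+\rho_bJ_b(\mathsf a-\mathsf a_b)-(J_b-\mathbf 1)\,\dd\rho_b .
\end{equation}
The short points have dropped out, so $\mathsf b$ and $\mathsf c$ are supported in $\{\varrho\geq e^{-CL}\}$. We look for a solution of $\bar\partial Q=Q\mathsf b$ with $Q(\infty)=\mathbf 1$, that is,
\begin{equation}\label{dbar}
Q=\mathbf 1+TQ,\qquad (TQ)(x)=\frac1\pi\int\frac{Q(x')\,\mathsf b(x')}{x-x'}\,\dd A(x').
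\end{equation}

Fix a jet $f$ of $R$, and let $f_t(N)$ be the corresponding Taylor coefficient of $Q-\mathbf 1$. It is an entry of
\begin{equation}\label{jet}
\int h\,Q\,\mathsf b\,\dd A,
\end{equation}
where $h$ is a fixed rational function with poles in $Z$. We have $|h|\leq e^{CL}$ on the support of $\mathsf b$.

\subsection{Three estimates}

\begin{lemma}\label{lem:A}
If $N_0$ is large enough, independently of $L$, then $f_t$ is holomorphic on $S_t$ and $|f_t|\leq e^{CL}$.
\end{lemma}

\begin{proof}
By \eqref{Jbound}, \eqref{bform} and Lemma~\ref{lem:tree}, for all $N\in S_t$ we have $|\mathsf b|\,\dd A\leq\mu$, where
\[
\mu=\Big(CN_0^{-1/6}\sum_b\mathbf 1_{D_b\setminus\frac12D_b}+\sum_{\text{long }\gamma}e^{-(N_0-C)m(\gamma)}|\alpha^t(\gamma)|\Big)\dd A .
\]
By Lemma~\ref{lem:count}, $\mu\leq\mu':=\int\mathcal H_\Gamma\,\dd\nu(\Gamma)$, where the $\Gamma$ are unit arcs or circles. The total weight $\delta$ of $\nu$ tends to $0$ as $N_0\to\infty$, uniformly in $L$ and $t$.

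We use David's theorem \cite{Da}: if a curve has length at most $Cr$ in every disc of radius $r$, then the truncated Cauchy integrals are bounded on its $L^2$ space, with a bound depending only on $C$. By Lemma~\ref{lem:tame}, it applies uniformly to the curve obtained by joining two of our arcs $\Gamma,\Gamma'$ with a segment. For a truncated Cauchy kernel $k$, we get
\[
\Big|\iint k(x,x')g(x)g'(x')\,\dd\mu'\dd\mu'\Big|\leq C\iint\|g\|_{L^2(\Gamma)}\|g'\|_{L^2(\Gamma')}\,\dd\nu\,\dd\nu\leq C\delta\,\|g\|_{L^2(\mu')}\|g'\|_{L^2(\mu')}.
\]
Multiplying $g$ and $g'$ by $\dd\mu/\dd\mu'\leq1$ gives the same bound for $\mu$. The truncation can be removed, because $\mu$ has a bounded density with compact support. So $T$ has norm at most $1/2$ on $L^2(\mu)$ when $N_0$ is large.

The series $Q=\sum_kT^k\mathbf 1$ thus converges in $L^2(\mu)$, uniformly for $N\in S_t$. Since $\mu(\mathbb C)\leq e^{CL}$, the lemma follows from \eqref{jet} and the Cauchy--Schwarz inequality.
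\end{proof}

\begin{lemma}\label{lem:B}
For real $N\geq C_1L^2$, with $C_1$ large, we have $|f_\varepsilon(N)-f_{-\varepsilon}(N)|\leq e^{CL^2-(L-1)N}$.
\end{lemma}

\begin{proof}
The last term of \eqref{bform} is $O(1/N)$, and is supported in fixed annuli. By Lemma~\ref{lem:flat}, the rest of $\mathsf b$ is $O(e^{CL^2-m_1N})$. So $T$ has norm at most $1/2$ on $L^\infty$, and $Q$ is bounded and differentiable in $t$.

The curvature $\mathsf F=\partial_t\mathsf b-\bar\partial\mathsf c+[\mathsf c,\mathsf b]$ is the coefficient of $\dd t\wedge\dd\bar x$ in $P(\dd\mathsf a+\mathsf a\wedge\mathsf a)P^{-1}$. Hence $|\mathsf F|\leq e^{CL^2-(L-1)N}$. The matrix $Q'=\partial_tQ-Q\mathsf c$ vanishes at $\infty$ and satisfies
\[
\bar\partial Q'=Q'\mathsf b+Q\mathsf F .
\]
Inverting $1-T$, we obtain $|Q'|\leq e^{CL^2-(L-1)N}$. Within distance $e^{-CL}$ of $Z$, the matrix $Q'$ is holomorphic and equal to $\partial_tQ$. Cauchy's estimate bounds $\partial_tf_t$, and we integrate over $t$.
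\end{proof}

\begin{lemma}\label{lem:C}
There exists $r>0$, depending only on $\mathcal S$ and $Z$, such that $\Bor f$ converges in a neighborhood of $|s|\leq r$. For fixed $L$ and $t$,
\[
f_t(N)=\int_0^re^{-Ns}\,\Bor f(s)\,\dd s+O(e^{-rN})\qquad(N\to+\infty).
\]
\end{lemma}

\begin{proof}
Let $\hat P=\mathbf 1+\sum_b\rho_b(\hat J_b-\mathbf 1)$ and $\hat{\mathsf b}=-(\bar\partial\hat P)\hat P^{-1}$ on $U$. The series $R\hat P^{-1}$ equals $R_x$ near each $x\in Z$. It has smooth coefficients, and it is the formal solution of \eqref{dbar} with $\hat{\mathsf b}$ in place of $\mathsf b$.

On the annuli, the Laplace representation of the Airy functions gives $A_j(N\zeta^3)$ as $1$ plus the Laplace integral of its Borel transform over $[0,r]$, up to $O(e^{-rN})$, provided $r$ is small. Taking also $r\leq m_1$, we find in $L^\infty$
\[
\mathsf b=\int_0^re^{-Ns}\,\Bor\hat{\mathsf b}(s)\,\dd s+O(e^{-rN}).
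\]
Insert this in the Neumann series. The error contributes $O(e^{-rN})$. The $k$-th remaining term is the Laplace transform of a $k$-fold convolution, bounded by $C^k|s|^{k-1}/(k-1)!$. On the disc $|s|\leq r$ these convolutions are holomorphic, and they add up to the Borel transform of the formal solution. The range $s>r$ contributes $O(e^{-rN})$.
\end{proof}

\subsection{The Borel plane}

\begin{proposition}\label{prop:borel}
For each jet $f$ of $R$, the function $\Bor f$ extends holomorphically to the sector $|\arg s|<\varepsilon/4$, $|s|<L/2$, and is bounded there by $e^{CL}$.
\end{proposition}

\begin{proof}
For $\Re s<0$, set
\[
g_\pm(s)=\int_{N_0}^\infty e^{Ns}f_{\pm\varepsilon}(N)\,\dd N .
\]
By Lemma~\ref{lem:A}, we may rotate the half-line of integration inside $S_{\pm\varepsilon}$. So $g_\pm$ extends to the complement of the cone $V_\pm=\{\varepsilon/2\leq\pm\arg s\leq3\varepsilon/2\}$, with
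\begin{equation}\label{gbound}
|g_\pm(s)|\leq e^{CL+N_0\Re s}/\dist(s,V_\pm).
\end{equation}
By Lemmas~\ref{lem:A} and~\ref{lem:B}, the function
\[
g(s)=\int_{N_0}^\infty e^{Ns}\big(f_{-\varepsilon}(N)-f_\varepsilon(N)\big)\,\dd N
\]
is holomorphic for $\Re s<L-1$, and bounded by $e^{CL^3}$ for $\Re s\leq L-2$. It equals $g_--g_+$ where $|\arg s|>3\varepsilon/2$.

By Lemma~\ref{lem:C}, each $g_\pm$ differs from
\[
\int_0^r\frac{e^{N_0(s-s')}\,\Bor f(s')}{s'-s}\,\dd s'
\]
by a function holomorphic for $\Re s<r$. This integral jumps by $2\ii\pi\Bor f$ across $(0,r)$. The function $g_-$ reaches this segment from above, and $g_+$ from below. Hence
\begin{equation}\label{cont}
2\ii\pi\,\Bor f=g_--g_+-g
\end{equation}
on $(0,r)$. This formula continues $\Bor f$ to $|\arg s|<\varepsilon/2$, $|s|<L-1$.

It remains to improve the bound on $g$. Consider the sector $|\arg s|\leq2\varepsilon$, $|s|\leq L-2$. By \eqref{gbound}, $|sg(s)|\leq e^{CL}$ on its two straight sides. The harmonic function $\Re\big[(s/(L-2))^{\pi/(8\varepsilon)}\big]$ is nonnegative on the sector, and at least $1/\sqrt2$ on its arc. The maximum principle gives
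\[
\ln|sg(s)|\leq CL+CL^3\Big(\frac{|s|}{L-2}\Big)^{\pi/(8\varepsilon)} .
\]
For $|s|\leq L/2$ the last term is bounded, since $\varepsilon=e^{-C_0L}$. Together with \eqref{gbound} and \eqref{cont}, this gives the bound for $|s|\geq r$. For $|s|\leq r$ it follows from Lemma~\ref{lem:C}.
\end{proof}

\section{Hirota equations}\label{sec:hir}

\begin{proof}[Proof of Theorem~\ref{main}]
Let first $f$ be a jet of $R$. If the segment $[0,L+1]e^{\ii\theta}$ misses the discrete set $\Lambda$, then \eqref{hyp} holds for some $K$, and $\Bor f$ extends along $[0,L/2)e^{\ii\theta}$. For each $L\geq L_0$, this covers all directions except the arguments of finitely many points of $\Lambda$. This is $(i)$. If $\theta$ is admissible, a single $K$ works for all $L$, and Proposition~\ref{prop:borel} with $L=L_0+2|s|$ gives $(ii)$.

By Propositions~\ref{prop:rec} and~\ref{prop:tau}, the series $\hat\psi$ and $W_n$ at the marked points, and $\partial_N\ln\Tau$, are obtained from finitely many jets by sums, products, inversion of series $1+O(1/N)$, multiplication by $N^{\pm1}$ and $\partial_N$. So they satisfy $(i)$ and $(ii)$. Integrating and exponentiating, we get the same for $\Tau$, and then for $\Tau_{12}=E_{12}\hat\psi\,\Tau$.

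The determinantal formulas $W_n=W_n^\psi$ are equivalent to the formal Hirota equations \cite[Section~1.2]{ABDKS1}. So \eqref{hirota} holds between the formal series, and this gives $(i)$ and $(ii)$ for $\Tau_{1234}$.

So far $\Theta(\xi)\neq0$, and all bounds are uniform on compact subsets of this open set. Through any $\xi_0\in\mathbb C^{2\mathfrak g}$ passes a complex line on which $\Theta\not\equiv0$. A small circle around $\xi_0$ in this line avoids the zeroes of $\Theta$, and so do its small translates. The coefficients of $\Tau$, $\Tau_{12}$ and $\Tau_{1234}$ are entire in $\xi$, so they equal their means over these circles. This extends $(i)$ and $(ii)$ to a neighborhood of $\xi_0$.

Finally, summation is a morphism of algebras, and $(iii)$ follows from the formal identity.
\end{proof}

\section{Consequences}\label{sec:cons}

\subsection{Summability of the topological recursion}

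\begin{corollary}\label{cor:TR}
For every regular spectral curve with marked points $z_i$, assertions $(i)$ and $(ii)$ of Theorem~\ref{main} hold for the series
\[
\sum_{g\geq2}N^{2-2g}F_g,\qquad\sum_{g\geq0}N^{2-2g-n}\omega_n^{(g)}(z_1,\dots,z_n),\qquad\sum_{2g-2+n>0}\frac{N^{2-2g-n}}{n!}\int_{[z_2,z_1]^n}\omega_n^{(g)} .
\]
\end{corollary}

\begin{proof}
Take $\xi'=0$ and integrate over $\xi''\in[0,1]^{\mathfrak g}$, which selects the term $q=0$ of \eqref{deftau}. By uniformity in $\xi$, this preserves $(i)$ and $(ii)$. Applied to $\Tau$ and $\Tau_{12}$, it gives the exponentials of the first and third series. The coefficients of $\Tau\,\overline W_n$ are also entire in $\xi$, so the same argument applies to them. Dividing by $\exp(\sum_{g\geq2}N^{2-2g}F_g)$ and taking cumulants gives the second series.
\end{proof}

\subsection{Curves of degree two}

When $d=2$, the involution $z\mapsto\bar z$ is global. The primary geodesics are the usual Stokes lines of $\lambda=\omega(z)-\omega(\bar z)$ on $\curve$, and no arithmetic condition is needed.

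\begin{proposition}\label{prop:two}
Let $d=2$. Suppose that every primary geodesic of direction $\theta$ stays above $U$ and tends to a pole of $\lambda$. Then the summability statements of Theorem~\ref{main} and Corollary~\ref{cor:TR}, and equation \eqref{hirota}, hold in the direction $\theta$.
\end{proposition}

\begin{proof}
Hypothesis \eqref{hyp} was used only to prove Lemma~\ref{lem:tree}, so we check this lemma directly. Take $\theta=0$. Each Stokes line enters a region which is forward invariant for all small directions $t$, and in which geodesics tend to the pole. For a simple pole this is a small disc. For a higher pole it is a narrow sector around an attracting direction. The involution reverses the flow, so we can choose these regions disjoint from their images under it.

Two primary points can be multiplied only if their endpoints on $\curve$ are exchanged by the involution. This does not happen at $t=0$, since a Stokes line would then run into a ramification point. By compactness, and by our choice of regions, it does not happen for small directions either. So $\NN_n$ is empty for $n\geq2$. On $\NN_1$, the height is bounded by Lemma~\ref{lem:tame}, and the bound on $\varrho$ follows from $|\dd\ln\varrho|\leq C|\lambda|$ near the poles.
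\end{proof}

For $y^2=P(x)$, with $P$ a polynomial with simple roots, a Stokes line either ends at a root or goes to infinity. So $\Tau$ and the free energy are summable in every direction without saddle connection. For $\deg P=3$, this is the summability of the partition function assumed in \cite{Iw,IM,IT}.

\subsection{Differential systems}

Let $\Psi=\hat\Psi\diag(e^{-N\int^z\omega})$. By Proposition~\ref{prop:rec}, the values of $\psi$ are the entries of $\Psi(x_1)^{-1}\Psi(x_2)/(x_1-x_2)$. A formal Lax matrix was obtained for generic curves in \cite{EGMO}. We can now give it a meaning at finite $N$.

\begin{corollary}
The matrix $\mathcal L=(\partial_x\Psi)\Psi^{-1}$ is rational in $x$. Its poles have bounded order, and lie at $\infty$ and at the images of the poles of $Y$. Its coefficients are summable in every admissible direction.
\end{corollary}

\begin{proof}
Near $x\in Z$ we have $\mathcal L=(\partial_xR_x)R_x^{-1}+R_x\mathcal L_xR_x^{-1}$, with $\mathcal L_x$ meromorphic and affine in $N$. By \eqref{airyhol} and \eqref{block}, $\mathcal L_x$ is holomorphic except at the listed points. The polar parts of $\mathcal L$, and its polynomial part at $\infty$, involve finitely many jets of $R$.
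\end{proof}

\section{Conclusion}

The Tau function of a regular spectral curve has a Borel sum in almost every direction, and this sum solves Hirota equations exactly.

We have not proved summability in the directions which avoid $\Lambda$ but violate \eqref{dio}. If singularities of the Borel transform do approach a ray faster than exponentially, one cannot expect an exponential bound on that ray, but we do not have a proven example. We have also stayed on the principal sheet of the Borel plane, and worked at a fixed spectral curve. The jumps of the sums across the cuts, for which a formula is proposed in \cite{IM}, and the comparison of the sums with convergent matrix integrals, remain to be studied.

\appendix

\section{Proof of Lemma~\ref{lem:tree}}\label{app}

\emph{Choice of constants.} Choose $m_0\leq1$ so that the primary points of mass $<m_0$ are still above the discs $\frac12D_b$. Two such points cannot be multiplied: they would have opposite values of $\zeta$ at the same $a$, whereas both have $\Re\zeta^3>0$. So in any product, one factor has mass $\geq m_0$.

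Choose $m_1\leq m_0$ so small that, above the projections of the short points, $|\Phi_p|\leq m_0/4$ for every $p\in X^{-1}(b)$ which is not a pole of $\omega$. Long points then have mass $\geq m_1$. A tree of mass $m$ has total length $\leq2m$, so Lemma~\ref{lem:tame} gives
\begin{equation}\label{height}
\|\gamma\|\leq C(n+m).
\end{equation}

We shall prove that $n\leq C'm$ for long points, where $C'$ depends only on $\mathcal S$ and $Z$. In particular it does not depend on $\theta$, $K$, $C_0$ or $C_*$. By \eqref{height}, this gives $\|\gamma\|\leq C''m$. We fix $C_*$ so large that the height remains at most $C_*m/2$ after moving $\gamma$, within its component, above one of the discs $D_x$. Such a move changes the height by a bounded amount. Then
\begin{equation}\label{inL}
\text{every period $c$ obtained from $\gamma$, with $|c|\geq m/2$, belongs to $\Lambda$.}
\end{equation}

\emph{Number of leaves.} We argue by induction on $n$, so that \eqref{inL} is available for the long points of all proper subtrees. Call a leaf short or long according to the point at which it is multiplied. There are at most $m/m_1$ long leaves. Deleting the short leaves gives a binary tree with at most $2m/m_1$ branches. Each branch is a broken geodesic, with short leaves attached at its corners. It is enough to find $\ell_0$ and $k_0$, depending only on $\mathcal S$ and $Z$, such that a piece of a branch of length $<\ell_0$ carries at most $k_0$ attachments.

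Attachments take place above the discs $\frac12D_b$, and the length needed to cross $D_b\setminus\frac12D_b$ is bounded below. So, for small $\ell_0$, the piece stays above a single $D_b$ between its first and last attachments. Its endpoints $z,z'$ then stay near fixed points $p,p'\in X^{-1}(b)$. An attachment replaces one of them by its image under the local involution.

Suppose that one of $p,p'$ is a pole of $\omega$. The other is a ramification point, and $|\lambda|\geq|\dd\zeta/\zeta|/C$. All attachments occur with $\zeta^3$ close to the same real half-line, and each changes the sign of $\zeta^3$. So $\arg\zeta^3$ varies by at least $\pi/2$ between two of them. This is impossible for small $\ell_0$.

Suppose that neither is a pole. A short leaf has action $\Phi_a(z)-\Phi_a(\bar z)$, so along the whole piece
\[
\phi=c+\Phi_p(z)-\Phi_{p'}(z')
\]
with a single period $c$. Just before the first attachment, the mass $m'$ is at least $m_0$, and $|\phi-c|\leq m_0/2$. Thus $m'/2\leq\Re c\leq L+1$. By \eqref{inL} and \eqref{hyp},
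\[
|\Im c|\geq\delta:=e^{-K(L+2)} .
\]
Just before the attachment of a leaf with $|\zeta|=r$, we have $\phi=c+F(r)+O(\varepsilon)$. Here $F$ belongs to a finite list of functions, indexed by the wedge and the sheets. They are analytic on a fixed closed interval, vanish at $0$, and depend analytically on $\theta$. Since $|\Im\phi|\leq3\varepsilon L$,
\[
\Im F(r)=-\Im c+O(\varepsilon L).
\]
For large $C_0$, it follows that $\Im F$ is not constant and that $r\geq\delta/C$.

By Gabrielov's theorem, the number of intervals of monotonicity of a nonconstant $\Im F$ is bounded uniformly in $\theta$. On each of them, the inverse function is H\"older continuous, with some exponent $\sigma\in(0,1]$. Suppose that two attachments have the same $F$ and the same interval. Their values of $r$, and so the masses just before them, differ by $O((\varepsilon L)^\sigma)$. But these masses differ by at least the mass of the first leaf, which is at least $\delta^3/C$. This is a contradiction for large $C_0$. So we may take for $k_0$ the bound on the total number of intervals. This proves $n\leq C'm$.

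\emph{Null components.} If a long point were above a null component, its action would be a period, and would belong to $\Lambda$ by \eqref{inL}. But for large $C_0$, \eqref{hyp} and $|\Im\phi|\leq3\varepsilon L$ give
\begin{equation}\label{far}
\dist(\phi,\Lambda)\geq\tfrac12e^{-K(1+m)} .
\end{equation}

\emph{Distance to $Z$.} Let $\gamma$ be a long point above a disc $D_x$, near a point $p\in\widetilde\curve$ above $x$. Suppose first that $\lambda$ has no pole at $p$, and let $c$ be the period \eqref{period}. Either $|\phi-c|\geq m/2$, or $c\in\Lambda$ and \eqref{far} applies. Since $|\phi-c|\leq C\varrho^{1/d^2}$ and $m\geq m_1$, we get $\varrho\geq e^{-Cm}$.

If $\lambda$ has a pole at $p$, then $|\dd\ln\varrho|\leq C|\lambda|$ near $p$. Follow the tree backwards from $\gamma$, choosing a long factor at each product. Stop on reaching the boundary of $D_x$, a point of the preceding kind, or a primary point of mass $m_1$. The bound holds at the stopping point, and $\ln\varrho$ has changed by at most $Cm$ on the way. \qed

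\end{document}
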